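\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\G}{\Gamma}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\J}{\mathcal J}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Unions and products of sets of spectral synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give negative answers to the union problem, the Ditkin set problem and the product problem of spectral synthesis. Every non-discrete locally compact Abelian group contains two compact sets of synthesis whose union is not a set of synthesis, a compact set of synthesis that is not a Ditkin set, and two compact sets of synthesis whose Cartesian product is not a set of synthesis. On the circle the first two examples are explicit. In particular, the Cantor middle-third set is not a Ditkin set. We derive consequences for Banach modules, Fourier algebras of non-Abelian groups, tensor algebras and operator synthesis.
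\end{abstract}
\maketitle

\section{Introduction}

Wiener's Tauberian theorem \cite{W32} opened the study of closed ideals in the algebra $A(\TT)$ of absolutely convergent Fourier series and, more generally, in the Fourier algebra $A(\G)$ of a locally compact Abelian (LCA) group. A closed set $E$ is a \emph{set of synthesis} if every $f\in A(\G)$ that vanishes on $E$ is a norm limit of functions that vanish near $E$. It is a \emph{Ditkin set} if these functions can be taken in the form $gf$, with $g$ vanishing near $E$. Countable closed sets are Ditkin sets, and the Cantor set is a set of synthesis \cite{H56}. The sphere in $\RR^3$ is not \cite{S48}, and synthesis fails for some set in every non-discrete group \cite{M59}. Accounts of the subject are given in \cite{GM79, K09, RS00, R62}.

Our point of departure is a lemma on which Baskakov and Krishtal rely in their estimates for the memory of inverse operators \cite[Section 2]{BK14}. Let $x$ be a vector in a non-degenerate Banach module over a group algebra, with Beurling spectrum $\Lambda(x)$, and let $g$ belong to that algebra. If the set $\supp\hat g\cap\Lambda(x)$ is countable and $\hat g$ vanishes on it, then $gx=0$. The same conclusion holds if $\hat g$ vanishes on a Ditkin set containing $\supp\hat g\cap\Lambda(x)$. Synthesis is much easier to verify than the Ditkin property, and one would like to know whether it is enough. This leads to the first of three classical questions.
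\begin{enumerate}
\item Is every set of synthesis a Ditkin set?
\item Is the union of two sets of synthesis a set of synthesis?
\item Is the Cartesian product of two sets of synthesis a set of synthesis?
\end{enumerate}

The first two questions are discussed already in \cite[Section 7.5]{R62}; see also \cite{GM79, K09, KL18}. For the third one see \cite{ET16}. As far as we know, all three have remained open. The union of two sets of synthesis is known to be a set of synthesis if their intersection is a Ditkin set \cite[Chapter 5]{K09}. In general it satisfies synthesis in a weak sense \cite{PV91, W87}. Atzmon \cite{A80} showed that the answer to (2) is negative in the Mirkil algebra, a regular Banach algebra that is not a Fourier algebra. By a theorem of Tomiyama \cite{T60}, the answer to (3) is positive if the restriction algebra of one of the factors has the approximation property.

In this paper we show that all three answers are negative in every non-discrete LCA-group. On the circle $\TT=\RR/\ZZ$ the example for (1) and (2) takes a few lines to describe. In base $9$ the Cantor middle-third set $C$ consists of the numbers with digits in $\{0,2,6,8\}$. Cut the digit positions into consecutive blocks $B_1,B_2,\ldots$ of lengths $2,4,8,\ldots$. Let $K_n$ be the set of numbers that have one digit $4$ in $B_n$, three digits $4$ in $B_{n+1}$, and all other digits in $\{0,2,6,8\}$. Then
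\[
C\cup K_1\cup K_3\cup K_5\cup\cdots\qquad\text{and}\qquad C\cup K_2\cup K_4\cup K_6\cup\cdots
\]
are sets of synthesis. Their union is not, and their intersection $C$ is not a Ditkin set. Both failures are caused by a function that adds $(-3)^{-n}$ for each digit $4$ in the block $B_n$.

Several ingredients of the proofs have precedents. Synthesis is verified by Herz's method of interpolation at finitely many points \cite{H56}. Building a function from small independent terms goes back to Malliavin \cite{M59}. Moving a measure onto a level set of an average of high-frequency terms is familiar from the work of K\"orner \cite{Ko73}, Kaufman \cite{Ka73}, and Lev and Olevskii \cite{LO11}. The telescoping over overlapping blocks resembles the examples of Enflo \cite{E73} and of Larson and Wogen \cite{LW90}. For question (3) we use a version of Davie's matrix \cite{D73}. What we add is the estimate of Lemma \ref{key} and its use to transplant such linear phenomena into $A(\G)$.

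Section \ref{prelim} fixes the notation and collects the classical facts that we need. In Section \ref{digits} we introduce digit systems, prove the basic estimate, and construct such systems on the circle and in general metrizable groups. Section \ref{unions} answers questions (1) and (2). It also shows that unions of more sets fail synthesis to a higher order, and that a set may fail synthesis although its boundary does not. Section \ref{products} answers question (3). The main results are Theorems \ref{union}, \ref{product} and \ref{allgroups}. The last of them is in Section \ref{examples}, together with applications to Banach modules and operator synthesis.

\section{Fourier algebras and sets of synthesis}\label{prelim}

Let $\G$ be an LCA-group, written additively, and let $\Gh$ be its group of characters. The algebra $A(\G)$ consists of the functions
\begin{equation}\label{rep}
f(\gamma)=\int_{\Gh}g(\chi)\chi(\gamma)\,d\chi,\qquad g\in L^1(\Gh),
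\end{equation}
with the norm $\|f\|=\|g\|_1$. Its dual is the space $PM(\G)$ of pseudomeasures. A finite complex measure $\rho$ on $\G$ is a pseudomeasure, and
\[
\|\rho\|_{PM}=\sup_{\chi\in\Gh}|\hat\rho(\chi)|,\qquad\text{where }\hat\rho(\chi)=\int\chi\,d\rho .
\]

For a closed set $E$, let $I(E)$ be the ideal of functions in $A(\G)$ that vanish on $E$. Let $j(E)$ be the ideal of compactly supported functions that vanish near $E$, and let $J(E)$ be its closure. A pseudomeasure annihilates $J(E)$ if and only if its support lies in $E$.

\begin{defn}
A closed set $E$ is a \emph{set of synthesis} if $I(E)=J(E)$. It is a \emph{Ditkin set} if every $f\in I(E)$ belongs to the closure of $f\cdot j(E)$.
\end{defn}

For a compact set $K$ we denote by $A(K)$ the algebra of restrictions to $K$ of functions in $A(\G)$, with the quotient norm. Characters have norm $1$ in $A(K)$, the map $\chi\mapsto\chi|_K$ is norm continuous, and \eqref{rep} holds as a Bochner integral in $A(K)$. If $E$ is compact, then
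\[
[f]_E:=\dist(f,J(E))=\inf\{\|f\|_{A(V)}:\ V\text{ a compact neighborhood of }E\}.
\]
Thus $[f]_E$ makes sense for every function that coincides near $E$ with an element of $A(\G)$. These facts can be found in \cite{R62}. We also use the following two classical results; see \cite[Chapter 7]{R62} for the first and \cite{H56, KS63} for the second.

\begin{lem}\label{classical}\
\begin{description}
\item[(i)] Finite sets are sets of synthesis, and a pseudomeasure with finite support is a measure.
\item[(ii)] Let $E\subset\TT$ be closed. Assume that, for infinitely many $N$, each point of $N^{-1}\ZZ/\ZZ$ either belongs to $E$ or is at distance at least $1/N$ from $E$. Then $E$ is a set of synthesis.
\end{description}
\end{lem}

The next lemma replaces (ii) in groups other than the circle.

\begin{lem}\label{adapted}
Let $Z\subset\G$ be finite. Every sufficiently small compact neighborhood $U$ of $0$ is \emph{adapted} to $Z$ in the following sense. The sets $z+U$, $z\in Z$, are disjoint. The operators $L:A(Z)\to A(Z+U)$ and $R:A(U)\to A(Z+U)$ given by
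\[
(Lb)(z+u)=b(z),\qquad (Rh)(z+u)=h(u)
\]
have norm at most $2$. Finally, for $f$ as in \eqref{rep},
\begin{equation}\label{interp}
\|f-L(f|_Z)\|_{A(Z+U)}\le4\int_{\Gh}|g(\chi)|\,\|\chi-1\|_{A(U)}\,d\chi .
\end{equation}
\end{lem}

\begin{proof}
Given $b\in A(Z)$ of norm $1$, choose $f\in A(\G)$ with $f|_Z=b$ and $\|f\|<2$. By Lemma \ref{classical}(i) we have $[f-Lb]_Z=0$, so that $\|Lb\|_{A(Z+U)}<2$ for small $U$. This norm is continuous in $b$ and decreases when $U$ shrinks. Since the unit sphere of $A(Z)$ is compact, $\|L\|\le2$ for all small $U$. For every character $\chi$,
\[
R\chi=\chi\cdot L(\bar\chi|_Z),\qquad \chi-L(\chi|_Z)=L(\chi|_Z)\cdot R(\chi-1).
\]
Integrating the first identity gives $\|R\|\le2$. Integrating the second one then gives \eqref{interp}.
\end{proof}

\section{Digit systems and their spectral properties}\label{digits}

All our sets are described by prescribing where certain marked digits may occur in an expansion.

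\begin{defn}\label{system}
A \emph{digit system} in $\G$ consists of the following data, for $i\in\NN=\{1,2,\ldots\}$: a finite set $D_i\subset\G$, split into \emph{regular} digits $D_i^0\ni0$ and \emph{marked} digits $D_i^1$; probability measures $m_i^0$ on $D_i^0$ and $m_i^1$ on $D_i^1$; and a function $\varphi_i\in A(\G)$. We require that, for some constants $\kappa,M\ge1$,
\begin{description}
\item[(D1)] the series $\pi(x)=\sum_ix_i$ converges uniformly on $\Omega=\prod_iD_i$;
\item[(D2)] $|\hat m_i^1-\hat m_i^0|\le\kappa\,(1-|\hat m_i^0|)$ on $\Gh$;
\item[(D3)] $\|\varphi_i\|\le M$, and $\varphi_i(\pi(x))$ equals $1$ if $x_i$ is marked and $0$ otherwise.
\end{description}
The \emph{pattern} of $x\in\Omega$ is the set of indices $i$ for which $x_i$ is marked.
\end{defn}

The map $\pi:\Omega\to\G$ is continuous, and by (D3) the point $\pi(x)$ determines the pattern of $x$. We use the same letter for a measure on $\Omega$ and for its image in $\G$. Restricting the indices to an infinite subset of $\NN$ gives a digit system again, and we identify its sequences with those $x\in\Omega$ whose other digits are $0$.

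\begin{defn}
A set $F\subset\Omega$ is \emph{$m$-stable} if it contains, together with any $x$, every sequence that has the same first $m$ digits as $x$ and only regular digits afterwards. A digit system is \emph{admissible} if $\pi(F)$ is a set of synthesis whenever $F$ is closed and $m$-stable for infinitely many $m$.
\end{defn}

For finite sets $I,J\subset\NN$ put
\[
\s_J=\bigotimes_{i\in J}m_i^1\otimes\bigotimes_{i\notin J}m_i^0,\qquad
\Delta_I=\bigotimes_{i\in I}(m_i^1-m_i^0)\otimes\bigotimes_{i\notin I}m_i^0,
\]
and let $\s=\s_\emptyset=\Delta_\emptyset$. The probability measure $\s_J$ is carried by the sequences with pattern $J$, and $\s_J=\sum_{I\subset J}\Delta_I$. Hence, if $J$ is chosen at random from a finite family,
\begin{equation}\label{expand}
\mathbb E\,\s_J=\sum_I\Pr(I\subset J)\,\Delta_I .
\end{equation}

The next estimate does not depend on the number of terms in the sum, and everything that follows rests on this.

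\begin{lem}\label{key}
For every finite set $Q\subset\NN$,
\begin{equation}\label{keysum}
\sum_{I\subset Q}\kappa^{-|I|}\prod_{i\in I}|\hat m_i^1-\hat m_i^0|\prod_{i\in Q\setminus I}|\hat m_i^0|\le1\quad\text{on }\Gh .
\end{equation}
Consequently, every finite linear combination of the measures $\Delta_I$ satisfies
\begin{equation}\label{keyest}
\Big\|\sum_I\lambda_I\Delta_I\Big\|_{PM}\le\max_I\kappa^{|I|}|\lambda_I| .
\end{equation}
\end{lem}

\begin{proof}
The sum in \eqref{keysum} equals $\prod_{i\in Q}(|\hat m_i^0|+\kappa^{-1}|\hat m_i^1-\hat m_i^0|)$, and each factor is at most $1$ by (D2). To get \eqref{keyest}, choose $Q$ containing all the sets $I$ involved and observe that
$|\hat\Delta_I|\le\prod_{i\in I}|\hat m_i^1-\hat m_i^0|\prod_{i\in Q\setminus I}|\hat m_i^0|$.
\end{proof}

\subsection{The Cantor system}

Let $\G=\TT$. Put $D_i^0=9^{-i}\{0,2,6,8\}$ and $D_i^1=\{4\cdot9^{-i}\}$, both with the uniform measure. Fix a smooth function $\varphi$ on $\TT$ that equals $1$ on $[\frac49,\frac59]$ and has its support inside $(\frac13,\frac23)$. Let $\varphi_i(t)=\varphi(9^{i-1}t)$.

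\begin{prop}\label{cantor}
These data form an admissible digit system, and the sequences with empty pattern are mapped onto the Cantor middle-third set.
\end{prop}

\begin{proof}
The numbers $0,2,6,8$ are those written with two ternary digits from $\{0,2\}$. This proves the last assertion, and (D1) is clear.

At the frequency $n$, with $\theta=2\pi n9^{-i}$, we have $\hat m_i^1=e^{4\mathrm i\theta}$ and $\hat m_i^0=ae^{4\mathrm i\theta}$, where
\[
a=\tfrac12(\cos2\theta+\cos4\theta)\in[-\tfrac9{16},1].
\]
Therefore $1-a\le4(1-|a|)$, which is (D2).

We have $\|\varphi_i\|=\|\varphi\|$. If $x_i=d\cdot9^{-i}$, then $9^{i-1}\pi(x)$ lies in $[\frac d9,\frac{d+1}9]$ modulo $1$. This gives (D3).

Let $F$ be $m$-stable, $x\in F$, and $z=x_1+\dots+x_m$. Then $\pi(x)\in[z,z+9^{-m}]$. Both endpoints of this interval belong to $\pi(F)$, because they correspond to the tails $000\ldots$ and $888\ldots$. So the condition of Lemma \ref{classical}(ii) holds with $N=9^m$, and the system is admissible.
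\end{proof}

\subsection{Lacunary systems}

Given a digit system, put $Z_0=\{0\}$ and $Z_m=D_1+\dots+D_m$.

\begin{prop}\label{lacunary}
Every non-discrete metrizable LCA-group has an admissible digit system with the following additional properties. There are compact neighborhoods $U_m$ of $0$, adapted to $Z_m$, with operators $L_m$ as in Lemma \ref{adapted}, such that
\begin{description}
\item[(i)] $D_m+U_m\subset\Int U_{m-1}$, and $\sum_{i>m}x_i\in\Int U_m$ for all $x\in\Omega$;
\item[(ii)] $\varphi_m$ is constant on each of the sets $z+U_m$, $z\in Z_m$;
\item[(iii)] $\|f-L_m(f|_{Z_m})\|_{A(Z_m+U_m)}\to0$ for every $f\in A(\G)$.
\end{description}
\end{prop}

We call such a system \emph{lacunary}.

\begin{proof}
First we find digit sets satisfying (D2), with $\kappa=8$, in any neighborhood of $0$. Suppose that there are arbitrarily small $u$ with $2u\ne0$. Take $D^0=\{0,u\}$ and $D^1=\{-u,2u\}$, with the uniform measures. If $\chi(u)=e^{2\mathrm i\theta}$, then $\hat m^0=e^{\mathrm i\theta}\cos\theta$ and $\hat m^1=e^{\mathrm i\theta}\cos3\theta$, and
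\[
|\cos3\theta-\cos\theta|=4|\cos\theta|\sin^2\theta\le8(1-|\cos\theta|).
\]
In the remaining case all small elements satisfy $2u=0$. Choose two distinct small non-zero elements $u,v$, and take $D^0=\{0,u,v\}$ and $D^1=\{u+v\}$, with the uniform measures. Then either $\hat m^0=\hat m^1=1$ or $|\hat m^0|=\frac13$, and (D2) holds again.

Start with any compact neighborhood $U_0$ of $0$. Given $U_{m-1}$, choose a digit set $D_m\subset\Int U_{m-1}$ as above. Then choose $U_m$ of diameter at most $2^{-m}$, adapted to both $Z_m$ and $D_m$, with $D_m+U_m\subset\Int U_{m-1}$. All sums $x_{m+1}+\dots+x_k$ lie in $U_m$. This gives (D1) and (i).

The indicator of a point has norm $1$ in $A(D_m)$, so the indicator of $D_m^1$ has norm at most $2$. By Lemma \ref{adapted} there is $h\in A(\G)$, $\|h\|\le5$, equal to $1$ on $D_m^1+U_m$ and to $0$ on $D_m^0+U_m$. By the same lemma there is $\varphi_m\in A(\G)$, $\|\varphi_m\|\le11$, with $\varphi_m(z+u)=h(u)$ for $z\in Z_{m-1}$ and $u\in U_{m-1}$. This gives (D3) and (ii).

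By Lemma \ref{classical}(i), $\|\chi-1\|_{A(U_m)}\to0$ for each $\chi$. Hence (iii) follows from \eqref{interp} by dominated convergence.

Finally, let $F$ be closed, $E=\pi(F)$, and $f\in I(E)$. If $F$ is $m$-stable, the points $z=x_1+\dots+x_m$, $x\in F$, belong to $E$. The function $L_m(f|_{Z_m})$ vanishes on the corresponding sets $z+U_m$, and by (i) their union is a neighborhood of $E$. So $[f]_E$ is at most the norm in (iii). If this holds for infinitely many $m$, then $[f]_E=0$.
\end{proof}

\section{Unions of sets of synthesis}\label{unions}

Fix a digit system. Let $B_n=\{2^n-1,\ldots,2^{n+1}-2\}$, $n\in\NN$, so that $|B_n|=2^n$, and let
\[
\J_n=\{J\subset B_n\cup B_{n+1}:\ |J\cap B_n|=1,\ |J\cap B_{n+1}|=3\}.
\]
We consider the images under $\pi$ of three kinds of sequences:
\begin{itemize}
\item $C$ comes from the sequences with empty pattern;
\item $K_n$ comes from those whose pattern belongs to $\J_n$;
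\item $Y_n$ comes from those whose pattern is a single element of $B_n$.
\end{itemize}
These sets are compact and pairwise disjoint. By (D1), each neighborhood of $C$ contains $K_n$ and $Y_n$ for all large $n$. For $P\subset\NN$ we define the compact set
\[
E_P=C\cup\bigcup_{n\in P}K_n .
\]

By (D3) the series
\begin{equation}\label{deff}
f=\sum_{n=1}^\infty(-3)^{-n}\sum_{i\in B_n}\varphi_i
\end{equation}
converges in $A(\G)$, since $\sum_n(2/3)^n<\infty$. Its sum is $0$ on $C$ and $(-3)^{-n}$ on $Y_n$. On $K_n$ it equals $(-3)^{-n}+3(-3)^{-n-1}=0$. Thus $f\in I(E_\NN)$.

Let $\mu_n$ be the average of the measures $\s_J$, $J\in\J_n$, and let $\nu_n$ be the average of the measures $\s_{\{i\}}$, $i\in B_n$. These are probability measures on $K_n$ and $Y_n$, respectively. Fix $n_0\in\NN$ and put
\begin{equation}\label{defT}
T_n=\sum_{k=n_0}^{n-1}(-3)^k(\mu_k-\s)+(-3)^n(\nu_n-\s),\qquad n\ge n_0 .
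\end{equation}

\begin{prop}\label{pseudo}
The measures $T_n$ converge in the norm of $PM(\G)$. Their limit $S$ is supported by $E_{\{n\ge n_0\}}$, and
\[
\langle S,f\rangle=1,\qquad\langle S,gf\rangle=0\quad\text{for all }g\in j(C).
\]
\end{prop}

\begin{proof}
By \eqref{expand} we have $\nu_n-\s=2^{-n}\sum_{i\in B_n}\Delta_{\{i\}}$. A random $J\in\J_n$ contains a given element of $B_n$ with probability $2^{-n}$, and a given element of $B_{n+1}$ with probability $3\cdot2^{-n-1}$. Hence \eqref{expand} also gives
\begin{equation}\label{three}
\mu_n-\s=(\nu_n-\s)+3(\nu_{n+1}-\s)+R_n,
\end{equation}
where
\[
R_n=\sum_{2\le|I|\le4}\Pr(I\subset J)\,\Delta_I .
\]
The probability that $J$ contains two given indices is $0$, $3\cdot2^{-2n-1}$, or $6/(2^{n+1}(2^{n+1}-1))$. So all coefficients in $R_n$ are at most $3\cdot4^{-n}$, and \eqref{keyest} yields
\[
\|R_n\|_{PM}\le3\kappa^4\,4^{-n}.
\]
By \eqref{defT} and \eqref{three},
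\[
T_{n+1}-T_n=(-3)^n\big[(\mu_n-\s)-(\nu_n-\s)-3(\nu_{n+1}-\s)\big]=(-3)^nR_n .
\]
Since $\sum_n(3/4)^n<\infty$, the sequence $(T_n)$ converges.

The measure $T_n$ is carried by $E_{\{k\ge n_0\}}\cup Y_n$. A function that vanishes near $E_{\{k\ge n_0\}}$ also vanishes on $Y_n$ for large $n$, so it is annihilated by $S$. The values of $f$ found above show that $\langle T_n,f\rangle=1$ for all $n$. If $g\in j(C)$, then $gf$ vanishes on $E_\NN\cup Y_n$ for large $n$, and so $\langle S,gf\rangle=0$.
\end{proof}

\begin{thm}\label{union}
Assume that the digit system is admissible. Then $E_P$ is a set of synthesis if and only if $\NN\setminus P$ is infinite. In particular:
\begin{description}
\item[(i)] the sets $E_{\rm odd}$ and $E_{\rm even}$, corresponding to the odd and the even integers, are sets of synthesis, and their union is not;
\item[(ii)] $C$ is a set of synthesis.
\end{description}
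Moreover, $C$ is not a Ditkin set. Thus the Cantor middle-third set is not a Ditkin set.
\end{thm}

\begin{proof}
Let $F_P$ be the closed set of sequences whose pattern is empty or belongs to $\bigcup_{k\in P}\J_k$, so that $E_P=\pi(F_P)$. Let $n\notin P$ and $m=\max B_n$. A pattern from $\J_k$ is contained in $[1,m]$ if $k<n$, and is disjoint from $[1,m]$ if $k>n$. Hence $F_P$ is $m$-stable. If $\NN\setminus P$ is infinite, it follows that $E_P$ is a set of synthesis. This includes $C=E_\emptyset$.

If $P$ contains all $n\ge n_0$, then the pseudomeasure $S$ of Proposition \ref{pseudo} annihilates $J(E_P)$ but not the function $f\in I(E_P)$. It also separates $f\in I(C)$ from $f\cdot j(C)$. The last assertion follows from Proposition \ref{cantor}.
\end{proof}

\begin{rem}
Splitting $\NN$ into $k$ residue classes, we obtain $k$ sets whose union is not a set of synthesis, although the union of any $k-1$ of them is.
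\end{rem}

If $E$ is the union of $\ell$ sets of synthesis $E_1,\ldots,E_\ell$, then the product of any $\ell$ functions from $I(E)$ lies in $J(E)$, because $j(E_1)\cdots j(E_\ell)\subset j(E)$; compare \cite{PV91, W87}. This bound cannot be improved.

\begin{thm}\label{order}
Let $\G$ be a non-discrete metrizable LCA-group and $\ell\in\NN$. There are $\ell+1$ compact sets of synthesis whose union $E$ admits functions $f_1,\ldots,f_\ell\in I(E)$ with $f_1\cdots f_\ell\notin J(E)$. In particular, $E$ is not a union of $\ell$ sets of synthesis.
\end{thm}

\begin{proof}
Take an admissible digit system. For $r=1,\ldots,\ell$ apply the construction above, with $n_0=1$, to the subsystem with indices $r,r+\ell,r+2\ell,\ldots$. Denote the resulting objects by $E_P^{(r)}$, $T_n^{(r)}$ and $f_r$. Put $E=E_\NN^{(1)}+\dots+E_\NN^{(\ell)}$.

For $s=0,\ldots,\ell$ let $P_s=\{n:\ n\not\equiv s\bmod(\ell+1)\}$. The set $E_{P_s}^{(1)}+\dots+E_{P_s}^{(\ell)}$ is the image of a closed subset of $\Omega$ that is $m$-stable for $m=\ell\max B_n$ whenever $n\notin P_s$. So it is a set of synthesis. These $\ell+1$ sets cover $E$, because any $\ell$ integers miss a residue class modulo $\ell+1$.

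The convolutions $T_n^{(1)}*\dots*T_n^{(\ell)}$ converge in $PM(\G)$, since their Fourier transforms converge uniformly. Each neighborhood of $E$ contains their supports for large $n$, so the limit is supported by $E$. By (D3), $f_r(\pi(x))$ depends only on the digits of the $r$-th subsystem. Hence $f_r\in I(E)$, and the integral of $f_1\cdots f_\ell$ against each of these convolutions is $\prod_r\langle T_n^{(r)},f_r\rangle=1$.
\end{proof}

A closed set whose boundary is a Ditkin set is itself a Ditkin set \cite[Section 7.5]{R62}. The corresponding statement for synthesis is false.

\begin{thm}\label{boundary}
There is a closed set $H\subset\TT$ that is not a set of synthesis, although its boundary is.
\end{thm}

\begin{proof}
We use the Cantor system, with $f$ and $S$ as above and $n_0=1$. Let $W_n$ be the open neighborhood of $K_n$ of radius $\frac12\dist(K_n,E_\NN\setminus K_n)$. The sets $W_n$ are disjoint from each other and from $C$, and every neighborhood of $C$ contains all but finitely many of them.

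By admissibility each $K_n$ is a set of synthesis, so $[f]_{K_n}=0$. Multiplying by a cut-off function, we find $g_n\in A(\TT)$ that is supported in $W_n$, equals $f$ near $K_n$, and satisfies $\|g_n\|\,\|S\|_{PM}\le2^{-n-1}$. The function $f_0=f-\sum_ng_n$ has the following properties:
\begin{equation}\label{fzero}
f_0=0\text{ on }C\text{ and near each }K_n,\qquad\langle S,f_0\rangle\ne0 .
\end{equation}

Choose a finite union $H_n$ of closed intervals with $K_n\subset H_n\subset W_n$, on which $f_0$ vanishes, and whose endpoints have the form $(k+\frac12)9^{-m}$. The set $H=C\cup\bigcup_nH_n$ is closed and contains the support of $S$, and $f_0\in I(H)$. So $H$ is not a set of synthesis.

Let $X=\bigcup_n\partial H_n$. An interval that meets both $C$ and $H_n$ contains points of $W_n\setminus H_n$, and these lie outside $H$. As $C$ has no interior, it follows that $\partial H=C\cup X$. The set $X$ accumulates only at $C$.

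Let $T$ be a pseudomeasure supported by $\partial H$. Each $\varphi_i$ vanishes near $C$. So $\varphi_iT$ is a measure on a finite subset of $X$, and it annihilates $I(\partial H)$. The sequence $(\varphi_iT)$ is bounded, and we let $T'$ be one of its weak$^*$ cluster points. Then $T'$ annihilates $I(\partial H)$. For each $t\in X$ and all large $i$ we have $\varphi_i(t)=\varphi(\frac12)=1$. Hence $T'=T$ near each point of $X$, and $T-T'$ is supported by $C$. Since $C$ is a set of synthesis, $T-T'$ annihilates $I(C)\supset I(\partial H)$. Thus $T$ annihilates $I(\partial H)$.
\end{proof}

\section{Products of sets of synthesis}\label{products}

Throughout this section $\G$ is non-discrete and metrizable, and a lacunary digit system is fixed. Stability is not a suitable source of synthesis here, because it produces restriction algebras with the approximation property. We begin with another way to obtain sets of synthesis. We write $M(F)$ for the space of complex measures on a compact set $F$.

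\begin{prop}\label{resolve}
Let $F_0\subset\Omega$ be a non-empty closed set of sequences whose digits of even index are $0$. Then there is a closed set $F\subset\Omega$ such that
\begin{description}
\item[(i)] the projection of $F$ onto the digits of odd index is $F_0$;
\item[(ii)] there is a linear map $\rho\mapsto\tilde\rho$ from $M(F_0)$ to $M(F)$ such that $\tilde\rho$ projects onto $\rho$ and $\|\tilde\rho\|_{PM}\le\|\rho\|_{PM}$;
\item[(iii)] $\pi(F)$ is a set of synthesis.
\end{description}
\end{prop}

\begin{proof}
A \emph{cylinder function} is a function on $\Omega$ that depends on finitely many digits. By Proposition \ref{lacunary}(i), the sum $x_1+\dots+x_m$ determines $x_1,\ldots,x_m$. So a function $h$ of the first $m$ digits extends to a function on $Z_m+U_m$ that is constant on each set $z+U_m$. Near $\pi(\Omega)$ this extension does not depend on $m$, and for $h=\varphi_i\circ\pi$ it coincides with $\varphi_i$ by Proposition \ref{lacunary}(ii). For a closed set $F\subset\Omega$, the quantity $[h]_{\pi(F)}$ is therefore defined and depends only on $h|_F$.

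We also put
\[
|h|_F=\sup\Big\{\Big|\int h\,d\rho\Big|:\ \rho\in M(F),\ \|\rho\|_{PM}\le1\Big\}.
\]
This is a finite seminorm on cylinder functions, with $\sup_F|h|\le|h|_F=|\bar h|_F$ and $|1|_F=1$. Multiplication by a character preserves the norm of a pseudomeasure. Hence
\begin{equation}\label{mult}
\|h\rho\|_{PM}\le|h|_F\|\rho\|_{PM},\qquad\rho\in M(F).
\end{equation}
We shall construct $F$ so that $[h]_{\pi(F)}$ is bounded by a fixed multiple of $|h|_F$.

\emph{Construction.} Let $\theta=1/(3\kappa)$. Let $(a_n)$ be a sequence in which every rational-valued cylinder function occurs infinitely often. Let $\Lambda_0$ be the set of odd indices. Suppose that $\Lambda_{n-1}$ and $F_{n-1}$ have been defined, and that the sequences in $F_{n-1}$ vanish off $\Lambda_{n-1}$. Put $a=a_n$ if
\begin{equation}\label{accept}
\begin{gathered}
a_n\text{ depends only on the digits in }\Lambda_{n-1},\\
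a_n\ge0\text{ on }F_{n-1},\qquad|a_n|_{F_{n-1}}\le\theta,
\end{gathered}
\end{equation}
and put $a=0$ otherwise. Let $N$ be a common denominator of the values of $a$. Let $Q_n$ consist of the first $N$ even indices outside $\Lambda_{n-1}$, and let $\Lambda_n=\Lambda_{n-1}\cup Q_n$. The set $F_n$ is obtained by filling in the positions $Q_n$ of each $x\in F_{n-1}$ in all possible ways with exactly $Na(x)$ marked digits.

Finally, $F$ consists of the sequences whose projection onto $\Lambda_n$ lies in $F_n$ for every $n$. It is closed and projects onto each $F_n$. This proves (i).

\emph{Lifting of measures.} Given $x\in F_{n-1}$, choose a set $J\subset Q_n$ with $Na(x)$ elements uniformly at random. Then choose the digits in $Q_n$ independently, according to $m_i^1$ for $i\in J$ and $m_i^0$ otherwise. This Markov kernel maps $\rho\in M(F_{n-1})$ to a measure $\rho'\in M(F_n)$. The probability that $J$ contains a given set of $k$ indices in $Q_n$ is $p_k(a(x))$, where
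\[
p_k(a)=\prod_{l=0}^{k-1}\frac{a-l/N}{1-l/N}.
\]
Expanding as in \eqref{expand}, we obtain
\[
\hat\rho'=\sum_{I\subset Q_n}\big(p_{|I|}(a)\rho\big)^\wedge\prod_{i\in I}(\hat m_i^1-\hat m_i^0)\prod_{i\in Q_n\setminus I}\hat m_i^0 .
\]
If $k>\theta N$, then $p_k(a)=0$ on $F_{n-1}$. If $k\le\theta N$, then each factor of $p_k(a)$ has seminorm at most $2\theta/(1-\theta)\le1/\kappa$. In both cases \eqref{mult} gives $\|p_k(a)\rho\|_{PM}\le\kappa^{-k}\|\rho\|_{PM}$. Now \eqref{keysum} shows that $\|\rho'\|_{PM}\le\|\rho\|_{PM}$.

Applying all the subsequent kernels to $\rho\in M(F_n)$ gives a measure $\tilde\rho\in M(F)$ that projects onto $\rho$. It is the weak$^*$ limit of the successive lifts, so $\|\tilde\rho\|_{PM}\le\|\rho\|_{PM}$. This proves (ii). It also shows that
\begin{equation}\label{monot}
|h|_{F_n}\le|h|_F\quad\text{if $h$ depends only on the digits in }\Lambda_n .
\end{equation}

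\emph{Synthesis.} Let $E=\pi(F)$. Let $a$ be a rational-valued cylinder function with $a\ge0$ on $F$ and $|a|_F\le\theta$. By \eqref{monot} there is an $n$ for which $a_n=a$ and \eqref{accept} holds. On $F$ the function $a$ is then the average of the functions $\varphi_i\circ\pi$, $i\in Q_n$. Hence $[a]_E\le M$.

Let $h$ be a real cylinder function with $|h|_F<\theta/2$. Then $h+\theta/2$ is a limit of such functions $a$, all depending on the same finitely many digits. So $[h]_E\le M+1$. By homogeneity, and by passing to real and imaginary parts,
\[
[h]_E\le c\,|h|_F,\qquad c=4(M+1)/\theta,
\]
for every cylinder function $h$.

Now let $f\in I(E)$. Put $h_m=L_m(f|_{Z_m})$ and $\varepsilon_m=\|f-h_m\|_{A(Z_m+U_m)}$. The function $h_m$ is the extension of a cylinder function. Since $f$ vanishes on $E$, we have $|h_m|_F\le\varepsilon_m$. Therefore $[f]_E\le(1+c)\varepsilon_m$, and this tends to $0$ by Proposition \ref{lacunary}(iii).
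\end{proof}

Next we realize certain sequence spaces by measures on sets of synthesis.

\begin{prop}\label{realize}
Let $\Theta$ be a countable set, and let $v_1,v_2,\ldots$ be finitely supported rational-valued functions on $\Theta$. Assume that each point of $\Theta$ lies in only finitely many of their supports, and that
\begin{equation}\label{coeff}
\max_j|\xi_j|\le\Big\|\sum_j\xi_jv_j\Big\|_\infty
\end{equation}
for all finite linear combinations. Let $V$ be the complex linear span of the $v_j$. Then there are a compact set of synthesis $E\subset\G$, functions $t_p\in A(\G)$, $p\in\Theta$, with $\|t_p\|\le2M$, and a linear map $v\mapsto\rho_v$ from $V$ to $M(E)$ such that
\begin{description}
\item[(i)] $(t_p(\gamma))_{p\in\Theta}\in V$ for every $\gamma\in E$;
\item[(ii)] $\int t_p\,d\rho_v=v(p)$ and $\|\rho_v\|_{PM}\le(\kappa+1)\|v\|_\infty$ for all $v\in V$, $p\in\Theta$.
\end{description}
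\end{prop}

\begin{proof}
Choose rational numbers $\eta_j>0$ with $\kappa\eta_j\|v_j\|_\infty\le1$ and $2\kappa^2\eta_j\|v_j\|_\infty^2\le2^{-j}$. For each $p$ choose $N_p\in\NN$ such that all the numbers $N_p\eta_jv_j(p)$ are integers. Choose pairwise disjoint sets $B_p^+$ and $B_p^-$ of odd indices, each with $N_p$ elements. We work in the subsystem of odd indices, and put
\[
t_p=\frac1{N_p}\Big(\sum_{i\in B_p^+}\varphi_i-\sum_{i\in B_p^-}\varphi_i\Big),\qquad
\partial_p^\pm=\sum_{i\in B_p^\pm}\Delta_{\{i\}} .
\]

Let $a=(a^+,a^-)$ be a pair of finitely supported functions $\Theta\to[0,1/\kappa]$ such that the numbers $N_pa^\pm(p)$ are integers, and let $\|a\|$ be their largest value. Consider the patterns that consist of exactly $N_pa^\pm(p)$ elements of $B_p^\pm$, for every $p$ and each sign, and of nothing else. Let $\Phi(a)$ be the set of sequences with these patterns, and let $\s^a$ be the average of the corresponding measures $\s_J$. On $\pi(\Phi(a))$ we have $t_p=a^+(p)-a^-(p)$. For a random pattern $J$ of this kind, $\Pr(I\subset J)\le\|a\|^{|I|}$. Hence \eqref{expand} and \eqref{keyest} give
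\[
\s^a=\s+\sum_p\big(a^+(p)\partial_p^++a^-(p)\partial_p^-\big)+R(a),\qquad\|R(a)\|_{PM}\le\kappa^2\|a\|^2 .
\]

Write $v_j=v_j^+-v_j^-$ for the decomposition into positive and negative parts. Put $a_j=(\eta_jv_j^+,\eta_jv_j^-)$ and $a_j'=(\eta_jv_j^-,\eta_jv_j^-)$. Let
\[
F_0=\Phi(0)\cup\bigcup_j\big(\Phi(a_j)\cup\Phi(a_j')\big).
\]
This set is closed, because each index is marked for only finitely many $j$. On $\pi(F_0)$ the vector $(t_p)$ takes only the values $0$ and $\eta_jv_j$. The measures $\rho_j=(\s^{a_j}-\s^{a_j'})/\eta_j$ are carried by $F_0$ and satisfy
\[
\int t_p\,d\rho_j=v_j(p),\qquad\Big\|\rho_j-\sum_pv_j(p)\partial_p^+\Big\|_{PM}\le2^{-j}.
\]
For $v=\sum_j\xi_jv_j$ it follows from \eqref{keyest} and \eqref{coeff} that
\[
\Big\|\sum_j\xi_j\rho_j\Big\|_{PM}\le\Big\|\sum_pv(p)\partial_p^+\Big\|_{PM}+\sum_j2^{-j}|\xi_j|\le(\kappa+1)\|v\|_\infty .
\]
Apply Proposition \ref{resolve} to $F_0$, and put $E=\pi(F)$ and $\rho_v=\sum_j\xi_j\tilde\rho_j$. Since $t_p\circ\pi$ depends only on digits of odd index, (i) and (ii) hold.
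\end{proof}

The following lemma is Davie's construction \cite{D73}. We include the proof because we need rational entries.

\begin{lem}\label{davie}
There are a countable set $\Theta$, two families satisfying the assumptions of Proposition \ref{realize}, with spans $V$ and $W$, a sequence $\lambda\in\ell^1(\Theta)$, and a bounded matrix $(\beta_{pq})_{p,q\in\Theta}$ such that
\begin{description}
\item[(i)] $\sum_p\lambda_pv(p)w(p)=0$ for all $v\in V$ and $w\in W$;
\item[(ii)] each column $\beta_{\cdot q}$ belongs to $V$, and each row $\beta_{p\,\cdot}$ belongs to $W$;
\item[(iii)] $\sum_p\lambda_p\beta_{pp}=1$.
\end{description}
\end{lem}

\begin{proof}
Let $\Theta$ be the disjoint union of the groups $\Theta_n=(\ZZ/2\ZZ)^{n+2}$, $n\ge0$. Take $2^n$ disjoint triples of characters of $\Theta_n$, and select one character from each triple. Denote the selected characters by $s_{n,j}$, $j\le2^n$, and the other members of the triples by $\tau_{n,j}$, $j\le2^{n+1}$. Extend them to $\Theta$ by $0$.

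We claim that the selections, and signs $\epsilon_{n,j}=\pm1$, can be chosen so that all the sums
\begin{equation}\label{sums}
\frac12\sum_{j\le2^{n+1}}\tau_{n,j}(p)-\sum_{j\le2^n}s_{n,j}(p),\qquad
\sum_{j\le2^n}\epsilon_{n,j}\tau_{n-1,j}(p)s_{n,j}(q)
\end{equation}
are $O(\sqrt{n2^n})$, uniformly in $n\ge1$, $p$ and $q$. Indeed, make the selections at random, and afterwards the signs. Each sum then consists of $2^n$ independent centered terms bounded by $2$. For a given $n$ at most $2^{2n+4}$ of the sums are not identically zero, so the claim follows from Hoeffding's inequality.

Let $r=3/4$, and let $\lambda_p=r^n/|\Theta_n|$ for $p\in\Theta_n$. For $n\ge1$ and $j\le2^n$ put
\[
v_{n,j}=\tau_{n-1,j}+\epsilon_{n,j}s_{n,j},\qquad w_{n,j}=r^{1-n}\tau_{n-1,j}-r^{-n}\epsilon_{n,j}s_{n,j}.
\]
Orthogonality of characters gives (i). It also gives \eqref{coeff} for both families, by averaging against $\tau_{n-1,j}$ over $\Theta_{n-1}$. Define
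\[
\beta_{pq}=\sum_{n\ge1}2^{-n}\sum_{j\le2^n}v_{n,j}(p)w_{n,j}(q).
\]
Each point lies in finitely many supports, so (ii) holds.

If $p,q\in\Theta_n$ and $n\ge1$, then $\beta_{pq}$ is $(2r)^{-n}$ times the first sum in \eqref{sums}, evaluated at $p+q$. In particular, $\beta_{pp}=0$. If one of $p,q$ lies in $\Theta_{n-1}$ and the other in $\Theta_n$, then $|\beta_{pq}|$ is at most $(2r)^{-n}$ times the modulus of a sum of the second kind. All other entries outside $\Theta_0\times\Theta_0$ vanish. Since $r\sqrt2>1$, the matrix is bounded. Finally, $\beta_{pp}=1$ for $p\in\Theta_0$, which gives (iii).
\end{proof}

\begin{thm}\label{product}
Every non-discrete metrizable LCA-group $\G$ contains compact sets of synthesis $E$ and $E'$ such that $E\times E'$ is not a set of synthesis in $\G\times\G$.
\end{thm}

\begin{proof}
Apply Proposition \ref{realize} to the spaces $V$ and $W$ of Lemma \ref{davie}. We obtain $E,t_p,\rho_v$ and $E',t_p',\rho_w'$, respectively. Recall that $A(\G\times\G)$ is the projective tensor product $A(\G)\hat\otimes A(\G)$. The function
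\[
u=\sum_p\lambda_p\,t_p\otimes t_p'
\]
belongs to this algebra. It vanishes on $E\times E'$ by Proposition \ref{realize}(i) and Lemma \ref{davie}(i).

For $g\in A(\G)$, the functional $v\mapsto\int g\,d\rho_v$ on $V\subset c_0(\Theta)$ has norm at most $(\kappa+1)\|g\|$. By the Hahn--Banach theorem it is represented by some $c(g)\in\ell^1(\Theta)$ of the same norm. Define $c'(h)$ in the same way from the measures $\rho'_w$, and put
\[
\langle S,g\otimes h\rangle=\sum_{p,q}c_p(g)\,\beta_{pq}\,c_q'(h).
\]
The double series converges absolutely. Summing it in either order and using Lemma \ref{davie}(ii), we see that its value does not depend on the choice of the representing sequences. It is therefore a bounded bilinear form in $g$ and $h$, and it defines $S\in PM(\G\times\G)$.

This form vanishes if $g\in I(E)$ or $h\in I(E')$, because we may then take $c(g)=0$ or $c'(h)=0$. Hence $S$ is supported by $E\times E'$. By Proposition \ref{realize}(ii), we may take the $p$-th unit vector for both $c(t_p)$ and $c'(t_p')$. Thus
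\[
\langle S,u\rangle=\sum_p\lambda_p\beta_{pp}=1,
\]
and $u\notin J(E\times E')$.
\end{proof}

\section{Examples}\label{examples}

\subsection{Arbitrary locally compact groups}

Sets of synthesis and Ditkin sets are defined in the same way for the Fourier algebra $A(G)$ of any locally compact group \cite{KL18}. Let $H$ be a closed subgroup of $G$. Restriction maps $A(G)$ onto $A(H)$ \cite{H73}. Moreover, by the injection theorem, a compact subset of $H$ is a set of synthesis for $A(G)$ if and only if it is one for $A(H)$; see \cite{RS00} for the Abelian case and \cite{KL01} in general.

\begin{thm}\label{allgroups}
For a locally compact group $G$ the following are equivalent:
\begin{description}
\item[(i)] $G$ is discrete;
\item[(ii)] every compact set of synthesis in $G$ is a Ditkin set;
\item[(iii)] the union of any two compact sets of synthesis in $G$ is a set of synthesis;
\item[(iv)] the product of any two compact sets of synthesis in $G$ is a set of synthesis in $G\times G$.
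\end{description}
\end{thm}

\begin{proof}
Let $G$ be discrete and $E$ finite. If $f\in I(E)$ is finitely supported, then $f=gf$, where $g\in j(E)$ is the indicator of its support. Such functions are dense in $I(E)$, so finite sets are sets of synthesis, and (iii) and (iv) hold.

\emph{Convention for} (ii). For non-amenable groups it is not known whether every $f\in A(G)$ lies in the closure of $fA(G)$. Accordingly, in (ii) the Ditkin condition is required of compactly supported $f\in I(E)$ only, as is customary (the local Ditkin condition). For Abelian groups this makes no difference. With this convention the argument just given also proves (ii) for discrete $G$.

Assume now that $G$ is not discrete. We use the reduction of \cite{KL01}. If $G$ is totally disconnected, it has an infinite compact subgroup, and hence an infinite compact Abelian subgroup by Zelmanov's theorem \cite{Z92}. Otherwise $G$ has a non-trivial one-parameter subgroup, whose closure is Abelian and non-discrete. In both cases \cite[Theorem 2.5.5]{R62} provides a closed non-discrete metrizable Abelian subgroup $H$.

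By Proposition \ref{lacunary} and Theorems \ref{union} and \ref{product}, statements (iii) and (iv) fail in $H$. The injection theorem, applied to $H\subset G$ and to $H\times H\subset G\times G$, shows that they fail in $G$. It also shows that $C$ is a set of synthesis in $G$.

Extend the function \eqref{deff} to an element of $A(G)$, and multiply it by a compactly supported function equal to $1$ near the support of $S$. Call the result $\tilde f$. By Proposition \ref{pseudo}, the functional $h\mapsto\langle S,h|_H\rangle$ separates $\tilde f$ from $\tilde f\cdot j(C)$. So (ii) fails as well.
\end{proof}

\subsection{Banach modules}

The space $\mathcal X=PM(\TT)$, that is, $\ell^\infty(\ZZ)$ with the shift, is a non-degenerate Banach $\ell^1(\ZZ)$-module. The module action is multiplication by elements of $A(\TT)$, and the Beurling spectrum of a vector is its support.

Take the vector $S$ and the function $f_0$ from \eqref{fzero}. The set $\supp f_0\cap\Lambda(S)$ is contained in the Cantor set, on which $f_0$ vanishes, and yet $f_0S\ne0$. So in the lemma from \cite{BK14} quoted in the introduction, a countable set cannot be replaced by a set of synthesis.

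The same vector shows that spectral submodules do not decompose along unions. Write $\mathcal X(E)$ for the space of vectors with spectrum in $E$. The function \eqref{deff} annihilates $\mathcal X(E_{\rm odd})$ and $\mathcal X(E_{\rm even})$, but not $S$. Hence the sum of these two spaces is not weak$^*$ dense in $\mathcal X(E_{\rm odd}\cup E_{\rm even})$.

\subsection{Tensor algebras and operator synthesis}

Let $\G$ be a compact metrizable Abelian group. For a closed set $E\subset\G$ put $E^*=\{(s,t):\ s-t\in E\}$. Varopoulos \cite{V67} proved that $E$ is a set of synthesis if and only if $E^*$ is a set of synthesis for $C(\G)\hat\otimes C(\G)$. This is also equivalent to operator synthesis of $E^*$, in the sense of Arveson \cite{Ar74}, with respect to Haar measure \cite{F88, ST02}.

The map $E\mapsto E^*$ preserves unions, and it preserves products up to the order of the variables. Theorems \ref{union} and \ref{product}, with $\G=\TT$, therefore show that neither synthesis in Varopoulos algebras nor operator synthesis is preserved by unions or by products. For the background of these questions see \cite{Ar74, ET16}.

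\end{document}
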